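# A short proof of compactness for finite-index constant mean curvature hypersurfaces in space forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z. Wang proved that, for $2\le n\le 6$, a complete two-sided constant mean curvature hypersurface of finite index is compact in $\mathbb S^{n+1}$, compact or minimal in $\mathbb R^{n+1}$, and compact in $\mathbb H^{n+1}$ above explicit mean curvature thresholds. That proof relies on the stable Bernstein theorem in $\mathbb R^7$. We give a short proof from the classical formulas of Bochner and Simons. It uses no Bernstein theorem, blow-up argument, curvature bound or Green function. It also lowers the hyperbolic thresholds for $3\le n\le6$ and covers $n=7$.

## 1. Introduction

Throughout, $F:M^n\to X_c^{n+1}$ is a smooth two-sided immersion into the simply connected space form of curvature $c$. The manifold $M$ is connected, has no boundary, and is complete in the induced metric $g$. The second fundamental form is $A$, and the mean curvature $H=\frac1n\operatorname{tr}A$ is constant. The stability form is
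$$Q(f)=\int_M|\nabla f|^2-(|A|^2+nc)f^2 .$$
We say that $M$ has *finite index* if $Q$ has finite index either on $C_c^\infty(M)$ or on its subspace of functions of mean zero. An open set $\Omega\subset M$ is *stable* if $Q\ge0$ on $C_c^\infty(\Omega)$, and hence on Lipschitz functions with compact support in $\Omega$.

**Theorem.** *Let $2\le n\le7$, let $M$ have finite index, and let $H^2+c>0$. If $n\ge3$, assume also that*
$$H^2\le K_n(H^2+c),\qquad (K_3,K_4,K_5,K_6,K_7)=\bigl(290,\ 40,\ 11,\ \tfrac{19}5,\ \tfrac43\bigr).\tag{1}$$
*Then $M$ is compact.*

Condition (1) is automatic when $c\ge0$. So for $2\le n\le 7$ and $M$ of finite index we obtain:

* In $\mathbb S^{n+1}$, $M$ is compact, for every $H$ including $H=0$.
* In $\mathbb R^{n+1}$, $M$ is compact or minimal.
* In $\mathbb H^{n+1}$ with $c=-1$, $M$ is compact if $n=2$ and $H^2>1$, or if $n\ge3$ and $H^2\ge K_n/(K_n-1)$.

| $n$ | 3 | 4 | 5 | 6 | 7 |
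|---|---|---|---|---|---|
| threshold for $H^2$ in [W] | $251/250$ | $207/200$ | $29/25$ | $5/3$ | none |
| threshold $K_n/(K_n-1)$ | $290/289$ | $40/39$ | $11/10$ | $19/14$ | $4$ |

Each new threshold is smaller than the old one. The theorem therefore contains the main results of Wang [W, Theorems 1.1–1.3 and Corollary 1.4]. It makes no assumption of properness, embeddedness, volume growth or bounded curvature.

### Previous results

The Euclidean statement is the finite-index form of a question of do Carmo. The case of surfaces goes back to da Silveira [dS] and López–Ros [LR]. For $n=3,4$ see Cheng [Ch] and Elbert–Nelli–Rosenberg [ENR], and for $n=5$ see Chen–Hong–Li [CHL] and Miranda [Mi]. Earlier hyperbolic thresholds appear in [Ch], [De] and [Mi].

To my knowledge, [W] is the best previous result for immersions, and it gives the only previous proof for $n=6$. Niu [Ni] settled the properly embedded Euclidean case in all dimensions. Gaia–Mazzeo–Miranda [GMM] showed that $H^2>1$ does not suffice in $\mathbb H^{n+1}$ for any $n\ge3$.

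The proof in [W] has three parts. First, it bounds $|A|$ by a blow-up argument and the stable Bernstein theorem of Hong–Li–Wang [HLW], whose proof includes computer-verified inequalities. Second, it constructs a decaying Green function with bounded logarithmic gradient. Third, it combines eight integral relations, with multipliers tuned separately in each dimension.

### What is new

1. **The first two parts are removed.** We prove a Caccioppoli inequality for positive solutions of $\Delta G=\varepsilon^2G$, with arbitrary Lipschitz cutoffs and no bound on $|A|$. For a suitable solution, the equation itself bounds $\int G$, and this controls the cutoff error.
2. **The third part becomes one computation for all $n$.** With $B=A-Hg$, we test stability with the shifted function $(|B|+s)\sqrt G$ for a constant $s$. The cross term absorbs the cubic term in Simons' identity. The result is a direct bound for the trace-free Ricci tensor. Only one scalar inequality, (16), remains to be evaluated.
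3. **The result is stronger.** The case $n=7$ and the lower thresholds come from the same argument. For $n=7$ the reduction in [W] is unavailable, since the stable Bernstein theorem fails in $\mathbb R^8$.

### What is borrowed

The scheme of combining weighted Bochner, divergence and Simons identities with stability is due to Hong–Li–Wang in the minimal case [HLW, Section 3]. It was adapted to constant mean curvature in [W], and it builds on Schoen–Simon–Yau [SSY] and Colding [Co]. The weight $G$, the tensor $Z$ and the test function $|\nabla G|/\sqrt G$ below come from [HLW, W], but we use no result of either paper. Concluding by a contradiction with infinite volume is standard; see [Fr, Ni].

## 2. Pointwise facts

The hypotheses of the theorem are scale invariant, so from now on we assume
$$n(H^2+c)=1 .$$
Put $B=A-Hg$ and $a=|B|$. Then $Q(f)=\int|\nabla f|^2-(a^2+1)f^2$. Define
$$\kappa=\sqrt{\tfrac{n-2}{n}},\qquad h=\sqrt{(n-2)K_n}\quad(\text{with }h=0\text{ if }n=2).$$
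By (1) we have $n\kappa|H|\le h$. For $n=2$ both sides are zero.

The Gauss equation and Simons' identity for constant mean curvature [NS] read
$$\operatorname{Ric}=\tfrac{n-1}{n}\,g+(n-2)HB-B^2,\qquad 
\tfrac12\Delta a^2=|\nabla B|^2+a^2-a^4+nH\operatorname{tr}B^3 .$$

Every trace-free symmetric endomorphism $L$ satisfies
$$|Lv|^2\le\tfrac{n-1}{n}|L|^2|v|^2.\tag{2}$$
This follows from Cauchy–Schwarz, since each eigenvalue is minus the sum of the others. In particular $\operatorname{tr}B^4\le\frac{n-1}na^4$. Hence $P=B^2-\frac{a^2}ng$ satisfies $|P|\le\kappa a^2$.

The trace-free Ricci tensor is $E=n\kappa^2HB-P$. Therefore
$$\operatorname{Scal}=n-1-a^2,\qquad |E|\le\kappa\,a(a+h).\tag{3}$$

Next we recall the refined Kato inequality of [SSY]. The tensor $\nabla B$ is totally symmetric and trace-free. At a point where $a>0$, diagonalize $B$ and put
$$\Sigma_1=\sum_k(\nabla_kB_{kk})^2,\qquad \Sigma_2=\sum_{i\ne k}(\nabla_kB_{ii})^2.$$
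Cauchy–Schwarz and the trace condition give $|\nabla a|^2\le\Sigma_1+\Sigma_2\le n\Sigma_2$. Thus
$$|\nabla B|^2\ge\Sigma_1+3\Sigma_2\ge\tfrac{n+2}n|\nabla a|^2.$$
The function $a$ is locally Lipschitz, and $\nabla a=0$ almost everywhere on $\{a=0\}$. Also $n|H\operatorname{tr}B^3|=n|H\langle P,B\rangle|\le ha^3$. So Simons' identity gives, almost everywhere,
$$\tfrac12\Delta a^2\ge\tfrac{n+2}{n}|\nabla a|^2-a^3(a+h).\tag{4}$$

## 3. A Caccioppoli inequality

We keep the assumptions of the theorem on $n$, $H$ and $c$. In this section, $C$ and the constants in $O(\cdot)$ depend only on $n$.

**Proposition.** *Let $\Omega\subset M$ be a stable open set, let $\varepsilon\ge 0$, and let $G>0$ solve $\Delta G=\varepsilon^2G$ on $\Omega$. Then every Lipschitz function $\eta\ge0$ with compact support in $\Omega$ satisfies*
$$\int(G+|\nabla G|)\,\eta^4\le C\int G\,\bigl(|\nabla\eta|^4+\varepsilon^4\eta^4\bigr).$$

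*Proof.* Put
$$u=\log G,\qquad w=|\nabla u|,\qquad q=\tfrac14w^2-1 .$$
Then $\Delta u=\varepsilon^2-w^2$. On $\{\eta>0\}$ define
$$d\mu=G\eta^4\,dV,\qquad \delta=\varepsilon+\frac{|\nabla\eta|}{\eta},\qquad S=1+\delta+a+w+|\nabla a|^{1/2}+|\nabla^2u|^{1/2}.$$
Since $\eta S$ is bounded, $\int S^4d\mu<\infty$. We write
$$f_1\preceq f_2\qquad\text{if}\qquad\int f_1\,d\mu\le\int f_2\,d\mu+C\int\delta S^3\,d\mu,$$
and $f_1\approx f_2$ if both $f_1\preceq f_2$ and $f_2\preceq f_1$. Terms of size $O(\delta^2S^2)$, and in particular $O(\varepsilon^2S^2)$, are $\approx0$.

It suffices to prove that $S^4\preceq0$. Indeed, Hölder's inequality then gives $\int S^4d\mu\le C\int\delta^4d\mu$, and the proposition follows because $1+w\le S^4$.

**Step 1. Integration by parts and stability.** Let $Y$ be a locally Lipschitz vector field with $|Y|\le CS^3$. From $\int\operatorname{div}(G\eta^4Y)\,dV=0$ we get
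$$\operatorname{div}Y+\langle Y,\nabla u\rangle\approx0.\tag{5}$$
For $Y=\psi\nabla u$, the left side equals $\langle\nabla\psi,\nabla u\rangle+\varepsilon^2\psi$. Hence
$$\langle\nabla\psi,\nabla u\rangle\approx0\qquad\text{for locally Lipschitz }\psi\text{ with }|\psi|\le CS^2.\tag{6}$$
Taking $Y=\nabla a^2$ and $Y=\nabla w^2$ in (5), and using (6), gives
$$\Delta a^2\approx0,\qquad\Delta w^2\approx0.\tag{7}$$

Now let $\phi$ be locally Lipschitz with $|\phi|\le CS$ and $|\nabla\phi|\le CS^2$. The function $f=\phi\,\eta^2\sqrt G$ satisfies
$$|\nabla f|^2=G\eta^4\Bigl(|\nabla\phi|^2+\tfrac12\langle\nabla\phi^2,\nabla u\rangle+\tfrac14w^2\phi^2+O(\delta S^3)\Bigr).$$
So $Q(f)\ge0$ and (6) give
$$a^2\phi^2\preceq|\nabla\phi|^2+q\,\phi^2.\tag{8}$$

**Step 2. Simons' inequality and the shifted test function.** By (4) and (7),
$$|\nabla a|^2\preceq\tfrac n{n+2}\,a^3(a+h).\tag{9}$$
Let $s=\frac{n+4}{2n+4}\,h$, the average of $h$ and $\frac{2h}{n+2}$. The arithmetic–geometric mean inequality gives
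$$(a+s)^2\ge(a+h)\Bigl(a+\tfrac{2h}{n+2}\Bigr)=\tfrac n{n+2}\,a(a+h)+\tfrac2{n+2}(a+h)^2 .$$
Multiply this by $a^2$, apply (8) with $\phi=a+s$, and use (9). The terms $a^3(a+h)$ cancel, leaving
$$a^2(a+h)^2\preceq\tfrac{n+2}2\,q\,(a+s)^2.\tag{10}$$
By (3), the left side controls $|E|^2$.

**Step 3. The Bochner and Bianchi identities.** Consider the trace-free tensor
$$Z=\nabla^2u+\tfrac1{n-1}\bigl(w^2g-du\otimes du\bigr)-\tfrac{\varepsilon^2}{n}g .$$
Bochner's formula and direct expansion give
$$\begin{aligned}
\tfrac12\Delta w^2&=|\nabla^2u|^2-\langle\nabla w^2,\nabla u\rangle+\operatorname{Ric}(\nabla u,\nabla u),\\
|Z|^2&=|\nabla^2u|^2-\tfrac1{n-1}\bigl(w^4+\langle\nabla w^2,\nabla u\rangle\bigr)+O(\varepsilon^2S^2).
\end{aligned}$$
By (6) and (7), it follows that
$$-\operatorname{Ric}(\nabla u,\nabla u)\approx|\nabla^2u|^2\approx|Z|^2+\tfrac1{n-1}w^4.\tag{11}$$

By (3), $|\operatorname{Ric}|\le CS^2$. Apply (5) to $Y=\operatorname{Ric}(\nabla u)$. The contracted Bianchi identity $\operatorname{div}\operatorname{Ric}=\frac12\nabla\operatorname{Scal}$ and (6) then give
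$$\langle\operatorname{Ric},\nabla^2u\rangle\approx-\operatorname{Ric}(\nabla u,\nabla u).$$
Since $\langle E,Z\rangle=\langle\operatorname{Ric},Z\rangle$, we conclude that
$$\begin{aligned}
(n-1)\langle E,Z\rangle&\approx\operatorname{Scal}\,w^2-n\operatorname{Ric}(\nabla u,\nabla u)\\
&\approx(n-1-a^2)w^2+n|Z|^2+\tfrac n{n-1}w^4 .
\end{aligned}$$
The left side is at most $\frac n2|Z|^2+\frac{(n-1)^2}{2n}|E|^2$. Multiplying by $2(n-1)$ gives
$$n(n-1)|Z|^2+2nw^4+2(n-1)(n-1-a^2)w^2\preceq\tfrac{(n-1)^3}{n}|E|^2.\tag{12}$$

We have $Z(\nabla u)=w\nabla w-\frac{\varepsilon^2}n\nabla u$, and $\nabla w=0$ almost everywhere on $\{w=0\}$. So (2), followed by (8) with $\phi=w$, gives
$$n(n-1)|Z|^2\succeq n^2|\nabla w|^2\succeq n^2(a^2-q)w^2.\tag{13}$$

Insert (13) in (12) and substitute $w^2=4(q+1)$. Bound $|E|^2$ by (3) and (10), and divide by $4$. The result is
$$T:=(q+1)(\alpha a^2+\beta q+\gamma)\ \preceq\ \lambda\,q\,(a+s)^2,\tag{14}$$
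where
$$\alpha=n^2-2n+2,\qquad\beta=n(8-n),\qquad\gamma=2(n+1)^2,\qquad\lambda=\frac{(n-1)^3(n^2-4)}{8n^2}.$$

**Step 4. Absorbing the right side.** Since $q+1\ge0$ and $\gamma\ge\beta>0$,
$$T\ge\beta(q+1)^2=\tfrac{\beta}{16}w^4\ge0 .$$
Put $m=(\sqrt\beta+\sqrt\gamma)^2$, so that $(q+1)(\beta q+\gamma)=mq+(\sqrt\beta\,q-\sqrt\gamma)^2$. Where $q>0$, this gives $T\ge q(\alpha a^2+m)$. By Cauchy–Schwarz,
$$(a+s)^2\le\Bigl(\frac1\alpha+\frac{s^2}m\Bigr)(\alpha a^2+m).$$
Therefore, where $q>0$,
$$\lambda\,q\,(a+s)^2\le\theta\,T,\qquad\theta:=\lambda\Bigl(\frac1\alpha+\frac{s^2}m\Bigr).\tag{15}$$
Where $q\le0$, (15) holds trivially.

We claim that $\theta<1$. For $n=2$ we have $\theta=0$. For $n\ge3$ the claim reads
$$s^2=\Bigl(\frac{n+4}{2n+4}\Bigr)^2(n-2)K_n<m\Bigl(\frac1\lambda-\frac1\alpha\Bigr).\tag{16}$$
The constants $K_n$ were chosen to satisfy this, as the last two columns show:

| $n$ | $\alpha$ | $\lambda$ | $m$ | $s^2$ | $m(1/\lambda-1/\alpha)$ |
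|---|---|---|---|---|---|
| 3 | 5 | $5/9$ | $>90$ | $142.1$ | $>144$ |
| 4 | 10 | $81/32$ | $>122$ | $<35.6$ | $>35.9$ |
| 5 | 17 | $168/25$ | $>152$ | $<13.64$ | $>13.67$ |
| 6 | 26 | $125/9$ | $>178$ | $<5.94$ | $>5.96$ |
| 7 | 37 | $1215/49$ | $>194$ | $<2.49$ | $>2.58$ |

Now (14) and (15) give $(1-\theta)T\preceq0$. Hence $w^4\preceq0$.

The other terms of $S^4$ follow in turn.

* By (8) with $\phi=1$, we have $1\preceq\frac14w^2\le\frac12+w^4$. So $1\preceq0$.
* By (10), $a^4\preceq Cw^2(a+s)^2\le\frac12a^4+C(1+w^4)$. So $a^4\preceq0$.
* By (9), (11) and (3), $|\nabla a|^2+|\nabla^2u|^2\preceq C(1+a^4+w^4)\preceq0$.
* Finally, $\delta^4\le\delta S^3\preceq0$.

Thus $S^4\preceq0$. ∎

## 4. Proof of the theorem

Suppose that $M$ is noncompact. We begin with two classical facts, due to Fischer-Colbrie [FC] and Frensel [Fr], and include their proofs.

**The complement of some compact set is stable.** Otherwise there are infinitely many $f_j\in C_c^\infty(M)$ with disjoint supports and $Q(f_j)<0$. Then $Q$ is negative definite on their span. The functions of mean zero in this span form an infinite-dimensional subspace, so both indices are infinite.

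**The volume of $M$ is infinite.** Given $x\in M$, let $V(t)$ be the volume of the intrinsic ball of radius $t$ about $x$. Let $v=\frac12\operatorname{dist}_{X_c}(F(\cdot),F(x))^2$. There are $t_0,C>0$, depending only on $n,c,H$, such that $|\nabla v|\le t$ and $\Delta v\ge n-Ct$ on this ball whenever $t\le t_0$.

The divergence theorem gives $(n-Ct)V(t)\le tV'(t)$ for almost every $t\le t_0$. So $e^{Ct}t^{-n}V(t)$ is nondecreasing, and $V(t_0)$ has a positive lower bound independent of $x$. A complete noncompact manifold contains infinitely many disjoint balls of radius $t_0$, so its volume is infinite.

We now use the proposition to show that the volume is finite.

**The function $G$.** Let $r$ be the intrinsic distance from a fixed point, and put $D_t=\{r<t\}$. Choose $r_0>0$ such that $M\setminus\overline{D_{r_0}}$ is stable. Below, $R>r_0+2$, and $C$ denotes constants independent of $R$.

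Call $\psi\in W^{1,2}(D_{3R})$ *admissible* if $\psi=1$ on $D_{r_0}$. No condition is imposed on $\partial D_{3R}$. The admissible functions form a closed affine subspace of a Hilbert space. So a unique admissible $G=G_R$ minimizes
$$\int_{D_{3R}}|\nabla G|^2+R^{-2}G^2 .$$
Call the minimum $J_R$. Truncation shows that $0\le G\le1$. Comparison with a fixed compactly supported function shows that $J_R\le C$. The Euler–Lagrange equation gives
$$J_R=\int_{D_{3R}}\langle\nabla G,\nabla\psi\rangle+R^{-2}G\psi\qquad\text{for every admissible }\psi.\tag{17}$$
Taking $\psi=1$, we get
$$\int_{D_{3R}}G\le CR^2.\tag{18}$$

**A uniform bound.** On the stable set $D_{3R}\setminus\overline{D_{r_0}}$, the function $G$ is smooth and solves $\Delta G=R^{-2}G$. By the strong maximum principle, on each component it is either positive or identically zero. Components of the second kind contribute nothing to either side of the proposition. So the proposition applies with $\varepsilon=1/R$.

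Let $\eta=1$ for $r_0+2\le r\le R$, let $\eta=0$ for $r\le r_0+1$ and for $r\ge2R$, and interpolate linearly in $r$. By the proposition and (18),
$$\int_{D_R\setminus D_{r_0+2}}(G+|\nabla G|)\le C\operatorname{Vol}(D_{r_0+2})+CR^{-4}\int_{D_{3R}}G\le C .$$
On the fixed ball $D_{r_0+2}$ we use $G\le1$ and $\int|\nabla G|^2\le J_R\le C$. Altogether,
$$\int_{D_R}(G_R+|\nabla G_R|)\le C.\tag{19}$$

**Conclusion.** In (17), take $\psi=\min\{1,(R-r)_+/(R-r_0)\}$. By (19),
$$J_R\le\frac{C}{R-r_0}+\frac C{R^2}\longrightarrow0\qquad\text{as }R\to\infty .$$
Thus $\int|\nabla G_R|^2\to0$, while $G_R=1$ on $D_{r_0}$. The Poincaré inequality on smooth connected compact domains containing $D_{r_0}$ shows that $G_R\to1$ in $L^2_{\rm loc}(M)$. Hence, for every $t$, (19) gives
$$\operatorname{Vol}(D_t)=\lim_{R\to\infty}\int_{D_t}G_R\le C,$$
with $C$ independent of $t$. So $M$ has finite volume, a contradiction. ∎

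## 5. Remarks

Under the assumptions of the theorem on $n$, $H$ and $c$, the whole of $M$ cannot be stable. It would be compact, and then $Q(1)<0$. If $Q\ge0$ on functions of mean zero, then $M$ is compact. It is therefore a geodesic sphere, by the classification of compact volume-preserving stable hypersurfaces in space forms [BCE].

The theorem says nothing about minimal hypersurfaces of $\mathbb R^{n+1}$. The flatness of stable ones for $n\le 6$, quoted in [W, Corollary 1.5], is the theorem of [HLW] and is neither used nor reproved here. We do not claim that the constants $K_n$ are optimal.
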